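\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\PGL}{PGL}

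\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[Smooth fibrations over the projective line]{Smooth fibrations over the projective line with varying birational type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth projective morphism onto the complex projective line whose fibers are rationally connected and fall into uncountably many stable birational classes. Thus the birational isotriviality of smooth families over $\PP^1$ does not extend to fibers of negative Kodaira dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to construct a fibration over the complex projective line which has no singular fibers and is not birationally isotrivial.

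\begin{thm}\label{main}
There exists a smooth fibration $f\colon X\to\PP^1$ over $\C$, with rationally connected fibers of dimension $8$, such that each fiber is stably birational to at most countably many other fibers.
\end{thm}

Fibrations are always projective and surjective, and have connected fibers. Two varieties are stably birational if they become birational after taking products with projective spaces. In particular, the birational variation $\Var(f)$ in Theorem \ref{main} is equal to $1$.

For fibers of nonnegative Kodaira dimension, birational variation forces singular fibers. Migliorini \cite{Mig95}, Kov\'acs \cite{Kov96}, and Viehweg--Zuo \cite{VZ01} proved in increasing generality that smooth families over $\PP^1$ or an elliptic curve are birationally isotrivial. The last of these results covers fibers with good minimal models. For a fibration with such fibers over an abelian variety, smooth over an open set $V$, Meng \cite[Theorem 1.1 and Corollary 1.5]{Men22} proved that
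$$\kappa(V)\ge\dim V^0(f_*\omega_X^{\otimes m})\ge\Var(f)$$
whenever $m>1$ and $f_*\omega_X^{\otimes m}\ne0$. Here $\kappa(V)$ is the log Kodaira dimension, and $V^0$ is the cohomological support locus. The bound $\kappa(V)\ge\Var(f)$ is a case of the Kebekus--Kov\'acs conjecture, proved by Taji \cite{Taj20}. The recent preprints \cite{Ope26a, Ope26b} together give this bound for all fibers of nonnegative Kodaira dimension and all bases with $\kappa(V)\ge0$.

These results leave open the case of uniruled fibers. Over $\PP^1$, blow-ups and projective bundles give smooth families which are not isotrivial, and there are also examples with Fano fibers, see \cite{Deb}. The examples known to us are all birationally isotrivial. Moreover, cohomology does not distinguish the fibers: the variation of Hodge structure is constant, and the cohomology of the total space splits with coefficients in any field, see \cite{BPX24}. Theorem \ref{main} shows that the birational type can vary nevertheless. Among curves, the projective line is the most restrictive base, since a family over it can be pulled back to all the others.

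\begin{coro}\label{base}
Let $V$ be a smooth quasi-projective complex variety with a nonconstant morphism to $\PP^1$, for instance any curve. Then there exists a smooth fibration over $V$ with rationally connected fibers which is not birationally isotrivial.
\end{coro}

Hence the hypotheses on the fibers cannot be removed from \cite{VZ01}, from the bound $\kappa(V)\ge\Var(f)$, or from the splitting conjecture \cite[Conjecture C]{MP21}. The cohomological splitting also fails to lift to the Grothendieck ring of varieties.

\begin{coro}\label{groth}
Let $f$ be as in Theorem \ref{main}. Then the classes $[X_t]$ take uncountably many values in the Grothendieck ring of complex varieties, and $[X]\ne[X_t]\cdot[\PP^1]$ for all but countably many $t$.
\end{coro}

We do not know whether the dimension $8$ is optimal, or what happens over bases such as $\PP^2$ which have no nonconstant morphism to $\PP^1$.

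To construct $f$, we project a family of plane cubics from a point moving on a conic. This gives triple covers with a moving branch divisor. We realize them as the covers which parametrize conic pencils in a fibration by sextic del Pezzo surfaces, while the double cover which parametrizes nets of twisted cubics stays fixed. For this we use a relative version of the classical family of sextic del Pezzo surfaces through a genus one curve, see \cite{Mer82}. The two branch divisors need not be transversal for the total space to be smooth. For du Val fibers this is Kuznetsov's regularity criterion \cite{Kuz21}, of which Lemma \ref{smooth} is a variant. Finitely many members of the resulting family still have determinantal singularities. We remove these in Lemma \ref{resolve}, at the cost of two extra dimensions.

To distinguish the fibers, we use the motivic volume of Nicaise--Shinder \cite{NS19}, which was applied to the variation of stable birational types in \cite{Shi19}. It reduces the problem to rationality questions over the function field of a surface of general type. A similar passage to nonclosed fields appears in \cite{Ret26}. We answer these questions with Brauer classes of Artin--Mumford type \cite{AM72} and the specialization method of \cite{Voi15, CTP16, Sch19}.

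\section{Preliminaries}

All fields have characteristic zero. By Tsen's theorem, the function field of a curve over an algebraically closed field has trivial Brauer group. We use this repeatedly.

Let $P$ be a Severi--Brauer scheme over a finite \'etale algebra $L$ over a field $K$. Its Weil restriction $\Res P$ is a form of a product of projective spaces, and it is rational if $P$ has a section. If $L$ is a field, the Galois invariant part of the geometric Picard group of $\Res P$ is generated by $\cO(1,\dots,1)$. Hence the kernel of $\Br K\to\Br K(\Res P)$ is generated by the corestriction of the class of $P$.

\begin{thm}[{\cite[Corollary 3.1.4, Theorems 2.4.2, 4.1.1 and 4.1.4]{NS19}}]\label{NS}
\leavevmode
\begin{enumerate}[\rm(i)]
\item Let $k$ be algebraically closed, and let $\cX$ be regular, flat and proper over $k[[\epsilon]]$, with reduced simple normal crossing special fiber $\sum_{i\in I}E_i$. In the free abelian group on stable birational classes over $k$, the element
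$$\sum_{\emptyset\ne J\subseteq I}(-1)^{|J|-1}\Big[\bigcap_{j\in J}E_j\Big]$$
depends only on the stable birational class of the geometric generic fiber.
\item Given two smooth proper families over a variety, the points over which the geometric fibers are stably birational form a countable union of closed subsets.
\end{enumerate}
\end{thm}

The next lemma is a form of Schreieder's specialization argument \cite{Sch19}.

\begin{lemma}\label{irr}
Let $\cY$ be a smooth quasi-projective scheme with geometrically integral fibers over a discrete valuation ring with residue field $\kappa$. Let $Y_0$ be its special fiber, and let $\alpha\in\Br Y_0$ be a nonzero class which vanishes at some $y\in Y_0(\kappa)$. Assume that $\alpha$ vanishes over the completion of $\kappa(Y_0)$ at every divisorial valuation over $\kappa$ with no center on $Y_0$. Then the generic fiber of $\cY$ is not stably rational.
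\end{lemma}

\begin{proof}
Embed $\cY$ as a dense open subset of a flat projective scheme with smooth generic fiber. Let $\eta$ be the generic point of $Y_0$. Both $\eta$ and $y$ lift to points of $\cY$ over the completion of $\cO_{\cY,\eta}$. If the generic fiber is stably rational, these two points are rationally equivalent on it. After specializing and restricting to $Y_0$, we find that $\eta$ and $y$ are rationally equivalent on $Y_0\otimes\kappa(\eta)$.

On a smooth compactification of $Y_0$ with simple normal crossing boundary, $\eta-y$ is therefore equivalent over $\kappa(\eta)$ to a cycle supported on the boundary. By assumption, $\alpha$ extends to the compactification and vanishes on every boundary component. Pairing with $\alpha$ gives $\alpha(\eta)=0$, a contradiction.
\end{proof}

On a smooth sextic del Pezzo surface, the three conic pencils form a Severi--Brauer scheme $P$ over a cubic \'etale algebra. The two nets of twisted cubics form a Severi--Brauer scheme $P'$ over a quadratic \'etale algebra. The following fact is well known, see \cite{Blu10}.

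\begin{lemma}\label{dp}
Let $X$ be a smooth sextic del Pezzo surface. If $P'$ has a section, then $X$ is stably birational to $\Res P$. If $P$ has a section, then $X$ is stably birational to $\Res P'$.
\end{lemma}

\begin{proof}
A point of $X$ splits both $P$ and $P'$. Conversely, assume that both are split. Then $X$ is birational to $\PP^2$ over an extension of degree at most $2$. Over an extension of degree $1$ or $3$, it is birational to a quadratic Weil restriction of $\PP^1$. The complement of the six lines is a torsor under a two-dimensional torus, and it has points of coprime degrees, so it is trivial. Since two-dimensional tori are rational, $X$ is rational. Now apply these facts to the generic fibers of the two projections of $X\times\Res P$ and of $X\times\Res P'$.
\end{proof}

\begin{lemma}\label{extend}
Let $\Sigma$ be a reduced curve on a smooth projective surface $B$ over an algebraically closed field. Assume that $\Pic B\to\Pic(\Sigma)/2$ is surjective. Then every Severi--Brauer scheme of relative dimension $1$ over $\Sigma$ is isomorphic to $\PP(\cV|_\Sigma)$ for some vector bundle $\cV$ on $B$.
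\end{lemma}

\begin{proof}
Since $\Br\Sigma=0$, the scheme comes from a bundle on $\Sigma$. After a twist, this bundle is an extension of $\cL|_\Sigma$ by $\cO_\Sigma$ for some $\cL\in\Pic B$. Choose a finite set $\Xi\subset B\setminus\Sigma$ such that no nonzero section of $\cL\otimes\omega_B(\Sigma)$ vanishes at all but one of its points. By Serre duality, $\Ext^2(I_\Xi\otimes\cL,\cO_B(-\Sigma))=0$. Thus the extension class lifts to $\Ext^1(I_\Xi\otimes\cL,\cO_B)$. By the Cayley--Bacharach criterion, the lift becomes locally free after we add the image of a general element of $\Ext^1(I_\Xi\otimes\cL,\cO_B(-\Sigma))$.
\end{proof}

We next extend cubic Weil restrictions across the branch locus.

\begin{defi}\label{defY}
Let $Z\to B$ be a triple cover of a variety which is locally of the form $\Spec L$, where $L=\cO_B[\theta]/(p)$ and $p$ is a monic cubic. Let $P\to Z$ be a Severi--Brauer scheme of relative dimension $1$. \'Etale locally on $B$, write $P=\PP(L^2)$. Consider the scheme of quotient modules $L^2\to\cQ$ which are locally free of rank $3$ over $B$ and on which $\theta$ has characteristic polynomial $p$. These schemes glue to a projective $B$-scheme $Y(P)$.
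\end{defi}

Let us describe $Y(P)$ and justify the gluing. Near a given point we can choose a basis $e_1,e_2$ of $L^2$ such that $e_1,\theta e_1,e_2$ is a basis of $\cQ$. The relations in $\cQ$ are then
$$a(\theta)e_1=ce_2,\qquad (\theta-z)e_2=b(\theta)e_1,$$
where $a=\theta^2+a_1\theta+a_0$ and $b=b_1\theta+b_0$. The condition on $\cQ$ is $p=(\theta-z)a-cb$. It determines $a$, and identifies this chart with the hypersurface
\begin{equation}\label{chart}
p(z)+c\,b(z)=0\quad\text{in }B\times\A^4_{z,c,b_0,b_1}.
\end{equation}
Thus $Y(P)$ is flat over $B$. It is the closure of its generic fiber $\Res P$, so it does not depend on $\theta$. Its fibers are integral, because cyclic quotients are dense in them. The relatively ample bundle $(\det\cQ)^{\otimes2}$, twisted by the inverse of the norm of $\det_L L^2$, descends. A point of \eqref{chart} is singular if and only if $c=b(z)=0$ and $z$ defines a singular point of $Z$.

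For $\xi\in L$, let $\xi^\#$ be the adjoint, so that $\xi\xi^\#=\Nm(\xi)$, and let $[\xi]_j$ be the coefficient of $\theta^j$. The Pl\"ucker coordinates of the quotient $(1,\xi)\colon L^2\to L$ span the same module as the eight functions
$$1,\qquad [\xi]_j,\qquad [\xi^\#]_j,\qquad \Nm(\xi)\qquad(j=0,1,2).$$
These are linearly independent on every fiber, and they embed $Y(P)$ locally in $B\times\PP^7$. If $p$ has distinct roots $x_1,x_2,x_3$, the fiber is the Segre threefold $(\PP^1)^3$. In the coordinates $\xi_i=\xi(x_i)$, a linear form is
$$h=h_0+h_1\xi_1+h_2\xi_2+h_3\xi_3+h_1'\xi_2\xi_3+h_2'\xi_1\xi_3+h_3'\xi_1\xi_2+h_0'\xi_1\xi_2\xi_3.$$
The dual variety is the hypersurface defined by Cayley's hyperdeterminant
$$\Det(h)=\sum_{i=0}^3(h_ih_i')^2-2\sum_{0\le i<j\le3}h_ih_i'h_jh_j'+4h_0h_1'h_2'h_3'+4h_0'h_1h_2h_3.$$

We put $\Delta(h)=\disc(p)\Det(h)$. This is a polynomial in the coefficients of $p$ and the eight coefficients of $h$. Indeed, along $x_1=x_2$ the functions $h_1,h_2,h_1',h_2'$ have at most simple poles, while $h_1+h_2$, $h_1'+h_2'$ and the other coefficients are regular. Hence $h_1h_1'-h_2h_2'$ has at most a simple pole, and $\Det(h)$ has at most a double pole. A change of $\theta$ or of the basis of $L^2$ multiplies $\Delta(h)$ by a unit.

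\begin{lemma}\label{smooth}
Assume that $B$ is smooth, and let $h$ be a linear form with coefficients in $\cO_B$ such that $\Delta(h)=0$ is a smooth divisor in $B$. Then the subscheme $\{h=0\}$ of $Y(P)$ is smooth wherever $Y(P)$ is smooth.
\end{lemma}

\begin{proof}
Let $\pi\colon Y\to\A^3$ be the universal family over the space of monic cubics. It is smooth as a variety by \eqref{chart}. Let $\Lambda$ be the variety of triples $(y,h,\eta)$, with $y\in Y$, $h\in\A^8$ and $\eta\in T^*_{\pi(y)}\A^3$, such that
$$h(y)=0,\qquad d_yh+\pi^*\eta=0.$$
Here we trivialize $\cO(1)$ near $y$. Since $Y$ is embedded in $\A^3\times\PP^7$, the variety $\Lambda$ is a vector bundle over $Y$, and so it is irreducible. Each triple defines a nonzero covector
$$\omega(\dot p,\dot h)=\dot h(y)-\eta(\dot p)$$
on $\A^3\times\A^8$. At a general point of $\Lambda$, this covector spans the conormal space of the family of dual hypersurfaces. Therefore $\Delta=0$ and $d\Delta\wedge\omega=0$ at a general point of $\Lambda$, and hence on all of $\Lambda$.

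Now suppose that $h$ vanishes to order two at a smooth point of $Y(P)=B\times_{\A^3}Y$. By linear algebra, there is an $\eta$ such that $(y,h,\eta)\in\Lambda$ and $\omega$ pulls back to zero on $B$. Then $\Delta(h)$ and its differential vanish at the corresponding point of $B$, contrary to the assumption.
\end{proof}

\section{Main results}

Throughout this section $T$, $S$ and $\Phi$ are projective lines, with coordinates $t$, $s$ and $\phi$. The base of our fibration will be $T$. We begin with the lemma which removes singular fibers.

\begin{lemma}\label{resolve}
Let $X\to T\times S$ be a morphism from a normal projective variety, and let $C_1,\dots,C_r$ be the graphs of distinct morphisms $T\to S$. Let $M\colon\cV_0\to\cV$ be an injective morphism of rank $2$ bundles on $X$ such that the divisor of $\det M$ is the pullback of $\sum C_i$. Call a point of $X$ \emph{special} if $M$ vanishes there and its image lies on at least two of the $C_i$. Assume the following.
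\begin{enumerate}[\rm(i)]
\item The morphism $X\to T$ is smooth at all points which are not special.
\item \'Etale locally at a special point, there are bases of $\cV_0$ and $\cV$ and a local equation $g$ of $\sum C_i$ such that the matrix of $M$ defines a smooth morphism from $X$ to $\{\det m=g\}\subset T\times S\times\A^4$.
\end{enumerate}
Then there is a smooth projective morphism $X'\to T$ such that $X'_t$ is birational to $X_t\times\PP^{r-1}$ for general $t$.
\end{lemma}

\begin{proof}
We use induction on $r$. If $r=1$, there are no special points. Otherwise, factor $g=g_1g'$, where $g_1$ defines $C_1$, and consider the subsheaf
$$\cS=M\cV_0+\cV(-C_2-\dots-C_r)\subset\cV.$$
At a point which is not special, either $M=\diag(1,g)$ in suitable bases, or one of $g_1,g'$ is a unit. In each case $\cS$ is locally free, and $\cS\to\cV$ has determinant $g'$. Let $X_1$ be the closure in $\PP(\cS)$ of the $\PP^1$-bundle over these points.

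Over the local model in (ii), the sheaf $\cS$ is generated by the columns of $m$ and of $g'\cdot\mathrm{id}$. Thus $X_1$ lies in the subscheme of a $\PP^3$-bundle defined by
$$g'\alpha=\beta m,\qquad g_1\beta=\alpha\adj(m),$$
where the homogeneous coordinates $\alpha,\beta$ are row vectors of length $2$. On a chart where an entry of $\alpha$ is nonzero, a change of basis of determinant $1$ in $\cV_0$ gives $\alpha=(1,0)$. The equations become
$$m=m'\diag(1,g_1),\qquad m'=\begin{pmatrix}m_{11}&-\beta_2\\ m_{21}&\beta_1\end{pmatrix},\qquad \det m'=g'.$$
So this chart is $\A^1\times\{\det m'=g'\}$. Similarly, on a chart where an entry of $\beta$ is nonzero, we arrange $\beta=(1,0)$ and get
$$m=\diag(g',1)\,m'',\qquad m''=\begin{pmatrix}\alpha_1&\alpha_2\\ m_{21}&m_{22}\end{pmatrix},\qquad \det m''=g_1.$$
This chart is $\A^1\times\{\det m''=g_1\}$, which is smooth over $T$ because $C_1$ is. All the charts are integral and normal, so they are charts of $X_1$.

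Let $M'\colon\cV_1\to\cV$ be the inclusion of the reflexive hull of the image of $\cS$ on $X_1$. Away from the codimension $2$ locus $g_1=g'=0$, this image is the image of $m'$ on the first chart, and of $\diag(g',1)$ on the second. Hence $\cV_1$ is locally free, and $M'$ is given by these matrices. It follows that $X_1$, $M'$ and $C_2,\dots,C_r$ satisfy (i) and (ii).
\end{proof}

We now choose degenerate families of genus one curves over $\C$. Let $\delta_1$ and $e$ be general binary forms on $S$ of degrees $2$ and $1$, and put
$$\delta_2=e^2+4\delta_1,\qquad\delta=\delta_1\delta_2,\qquad q=\delta_1(\phi+1)^2+e^2\phi,\qquad G_0=\delta_1q^2.$$
The form $\delta e$ has five distinct zeros. The discriminant of $q$ in $\phi$ is $\delta_2e^2$, and $G_0$ has bidegree $(4,6)$ on $\Phi\times S$. Let $\rho\colon T\to S$ be a triple cover which is simply branched over the four zeros of $\delta$, and let $\Gamma$ be its Galois closure. Then $\Gamma$ is an \'etale cyclic triple cover of the curve with function field $\C(S)(\sqrt\delta)$. We denote its character by $\chi$.

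\begin{lemma}\label{triangle}
There exist a projective plane $\Pi$, a smooth conic $W\subset\Pi$, and lines $\ell_t\subset\Pi$ whose equations are cubic forms in $t\in T$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The square of the determinant of the three lines $\ell_t$ with $\rho(t)=s$ is a nonzero constant times $\delta e^2$.
\item We have $\ell_t\cap W=w_1(t)+w(t)$, where $w_1,w\colon T\to W$ have degrees $1$ and $2$.
\item Let $v(t)$ be the vertex opposite to $\ell_t$ in the triangle over $\rho(t)$. Then $v\colon T\to\Pi$ is birational onto a curve of degree at least $2$. If $t^*$ is one of the four simple zeros of $\delta\circ\rho$, then $v$ is an immersion at $t^*$, no other point maps to $v(t^*)$, and $v(t^*)\notin W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi\subset|\cO_T(3)|$ be a general plane through the fiber of $\rho$ over $e=0$, and let $\ell_t$ consist of the divisors in $\Pi$ which contain $t$. The determinant of $\ell_{t_1},\ell_{t_2},\ell_{t_3}$ is the Vandermonde determinant times the equation of $\Pi$ evaluated at $t_1+t_2+t_3$. This gives (i).

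Write a fiber of $\rho$ as $t+t'+t''$. Then $v(t)$ is the unique divisor in $\Pi$ which contains $t'+t''$. If two distinct points have the same image, their residual pairs intersect, so this divisor is a whole fiber of $\rho$. Thus $v$ identifies the three points over $e=0$ and no others. Write $v(t)=a_tb_t$, where the quadratic form $a_t$ defines $t'+t''$ and $b_t$ is linear. At $t^*$, the form $a$ has a double root at which its derivative $\dot a$ does not vanish. If $dv$ vanished there, then $a$ would divide $\dot ab$, which is impossible.

The kernel of the evaluation map $\cO_T^3\to\cO_T(3)$ of the net $\Pi$ is $\cO_T(-1)\oplus\cO_T(-2)$. Its generators $\sigma_1(t),\sigma_2(t)$ span $\ell_t$. Put $w_1=\sigma_2+l\sigma_1$ for a general linear form $l$. In suitable coordinates $\sigma_1=(1,t,0)$, and the last entry of $\sigma_2$ is nonzero. Hence $w_1$ parametrizes a smooth conic $W$. A given point lies on at most three of the lines, so $W$ avoids the points $v(t^*)$. The incidence divisor in $T\times W$ has degree $3$ over $W$ and contains no fiber of either projection. Removing the graph of $w_1$ leaves the graph of a morphism $w$ of degree $2$.
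\end{proof}

Let $F_0=\prod_{\rho(t)=s}\ell_t$, a form of bidegree $(3,3)$ on $\Pi\times S$. It cuts out on $W\times S$ the reduced curve $\Sigma$ whose two components are the images of $(w_1,\rho)$ and $(w,\rho)$. They have degrees $1,2$ over $W$ and degrees $3,3$ over $S$. Since $\Pic^0(\Sigma)$ is divisible, Lemma \ref{extend} applies to $\Sigma\subset W\times S$. Since $w$ is a Galois cover, the pullback of $\Sigma$ by $w\times\mathrm{id}$ is a sum of three distinct graphs
$$C_1+C_2+C_3\subset T\times S.$$
Let $Q$ be the equation of $W$, and put
$$\cF=F_0+Q\cdot H^0(\Pi\times S,\cO(1,3))\cong\A^{12}.$$
Every $F\in\cF$ cuts out the same curve $\Sigma$.

Ternary cubics and binary quartics have invariants $c_4,c_6$, normalized so that the Jacobian of the associated genus one curve is $y^2=x^3-27c_4x-54c_6$, see \cite{Fis08}. For both $F_0$ and $G_0$ these are $(b^2,-b^3)$, where $b$ is a nonzero constant times $\delta e^2$. We rescale $F_0$ so that the invariants agree. Let $k$ be the algebraic closure of $\C((\tau))$.

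\begin{lemma}\label{deform}
There exist $F\in\cF(\C[[\tau]])$ and a form $G$ of bidegree $(4,6)$ over $\C[[\tau]]$ which reduce to $F_0$ and $G_0$, have the same invariants, and satisfy the following over $k$.
\begin{enumerate}[\rm(i)]
\item The surface $E=\{F=0\}$ is smooth, and all its fibers $E_s$ are integral.
\item If $x\in W$ and $s$ is a multiple root of $F(x,\cdot)$, then $E_s$ is smooth.
\item Each quartic $G(\cdot,s)$ has a simple root, and the curve $\{G=0\}$ is smooth.
\item The sextics $G(0,\cdot)$ and $G(\infty,\cdot)$ have distinct roots.
\end{enumerate}
\end{lemma}

\begin{proof}
A general $F\in\cF$ satisfies (i) and (ii). The smoothness statements follow from Bertini's theorem, since at a base point we can add any multiple of $dQ$ to the differential. For fixed $s$, the cubics $F(\cdot,s)$ form an affine $3$-space. A line contained in one of them meets $W$ inside a fixed finite scheme, so there are finitely many such lines. Each is contained in at most a one-parameter family of the cubics. Thus nonintegral cubics have codimension at least $2$ for each $s$.

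Condition (iii) follows from (i) and the equality of invariants. Indeed, choosing a flex shows that $E$ is \'etale locally over $S$ a smooth Weierstrass surface. So at each singular fiber, either the discriminant or $c_6$ has a simple zero. This is impossible if $G(\cdot,s)$ is a square. Moving a simple root to infinity, we see that $y^2=G$ is also locally this Weierstrass surface.

The pairs $(F,G)$ with equal invariants are defined by $13+19$ equations in a space of dimension $12+35$. Let $I$ be an irreducible component through $(F_0,G_0)$. It has dimension at least $15$ and is invariant under $\PGL_2$. We show in three steps that $I$ dominates $\cF$. A general point of $I$ then satisfies (i)--(iv), and we take a suitable arc in $I$.

First, the fiber over $F_0$ has dimension at most $4$ at $G_0$. Its members have a repeated factor. Near $G_0$ they have no factor of degree $1$ in $\phi$, are not squares, and have no factor of degree at least $4$ depending only on $s$, since these are closed conditions. So they have the form $c(s)q'^2$ with $\deg c=2$ and $c\disc(q')=\delta e^2$. Up to scaling there are finitely many choices of $c$. The middle coefficient of $q'$ has three parameters. It determines the product of the other two coefficients, which is nonzero near $q$, and this leaves one more parameter. We deduce that the image of $I$ has dimension at least $11$.

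Second, the surface $\{F=0\}$ has only du Val singularities outside a subset of dimension $10$ in $\cF$. At a point $z$ off $W\times S$, the $1$-jet of $F$ is arbitrary. So the pairs $(F,z)$ with $z$ singular form a variety of dimension $11$, and those $F$ with nonisolated singularities form a set of dimension at most $10$. Adding $Q\cdot(s-s(z))\cdot l$, where $l$ is a linear form vanishing at $z$, shows that a Hessian of rank at most $1$ is a further condition. On $W\times S$, only the finitely many singular points of $\Sigma$ can be singular. There the same two conditions are independent, as we see by taking $l(z)\ne0$. The remaining surfaces have only singularities of type $A$.

Third, if $\{F=0\}$ is du Val, then its fiber in $I$ consists of finitely many $\PGL_2$-orbits. The minimal resolution is a relatively minimal elliptic surface with $\chi(\cO)=3$. Since $c_4^3-c_6^2$ has degree $36$, the Weierstrass equation of the Jacobian $J$ is minimal everywhere. The $\PGL_2(\C(s))$-orbits of our quartics inject into the finite set of classes in $H^1(\C(s),J[2])$ which are unramified away from the discriminant. Within one orbit, a quartic is determined up to $\PGL_2(\C)$ by choosing, for each point of $S$, a vertex of the Bruhat--Tits tree at which a fixed representative is integral. The valuation of a quartic is concave along paths in the tree. As its roots are distinct, the integral vertices form a bounded subtree, which is a single vertex away from the discriminant. If this subtree were infinite, some vertex would have infinitely many integral neighbors. Passing to a general neighbor lowers the valuation by $2$, so the quartic would be divisible by the square of a uniformizer. This contradicts minimality.

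The general fiber of $I$ over its image therefore has dimension at most $3$, and the image has dimension $12$.
\end{proof}

We fix $F$ and $G$ as in Lemma \ref{deform}, and work over $k$. Let $E'$ be the double cover $y^2=G$ of $\Phi\times S$. Over $k(S)$, the curves $E$ and $E'$ are a $3$-covering and a $2$-covering of their common Jacobian $J$. Since $J[6]\cong J[3]\times J[2]$, there is a twist $(D,\cM)$ of $J$ with six times its origin such that
$$E_{k(S)}=\Pic^2D,\qquad E'_{k(S)}=\Pic^3D.$$
Three points of $E$ are collinear, and two points of $E'$ are conjugate, exactly when their sum is the class $\cM$. A flex of $E$ and a simple root of $G$ exist \'etale locally on $S$. Their difference is a point $o\in D$ with $6o=\cM$. Thus the minimal regular model of $D$ is locally the Weierstrass surface, and $z\mapsto3o-z$ identifies it with $E$.

The complete linear systems on $D$ form Severi--Brauer schemes $P$ and $P'$, of relative dimensions $1$ and $2$, over the loci where $E$ and $E'$ are smooth over $S$. They extend to $E$ and $E'$, since an Azumaya algebra on a smooth surface extends over finitely many points. Put
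$$B=\Pi^\vee\times S,\qquad Z=\{(\ell,s,z)\mid z\in\ell\cap E_s\}.$$
By Lemma \ref{deform}(i), $Z$ is a triple cover of $B$. Let $\cY\to B$ be the scheme of Definition \ref{defY} for the pullback of $P$.

\begin{lemma}\label{pencil}
There is a divisor $\cX\subset\cY\times\Phi$, flat over $B\times\Phi$, with the following properties.
\begin{enumerate}[\rm(i)]
\item It is locally defined by a linear form $h$ such that $\Delta(h)$ is a unit times $G$.
\item If $E_s$ is smooth, $\ell$ is transversal to it, and $G(\phi,s)\ne0$, then the fiber of $\cX$ is a smooth sextic del Pezzo surface. Its Severi--Brauer schemes are the restrictions of $P$ and $P'$.
\item If $E_s$ is smooth and $\ell$ is tangent to it, then the noncyclic quotients form a line in the fiber of $\cY$. This line is not contained in $\cX$ for any $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cL_1,\cL_2,\cL_3$ be distinct classes of degree $2$ with sum $\cM$. By the base point free pencil trick, $\bigotimes H^0(\cL_i)\to H^0(\cM)$ is surjective. So the image of $D$ in $\prod|\cL_i|$ lies on exactly a pencil of hyperplane sections. Given a class $\cN$ of degree $3$, embed $D$ in $\PP^2$ by $\cN$ and project $\PP^2$ from the three points $\cN-\cL_i$. The image of $\PP^2$ is a member of the pencil. It is singular if $2\cN=\cM$. Otherwise it is a smooth sextic del Pezzo surface, whose conic pencils restrict to the $|\cL_i|$ and whose nets restrict to $|\cN|$ and $|\cM-\cN|$. This identifies the pencil with $\Phi$. We define $\cX$ as the closure of the resulting family, so (ii) holds.

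Locally, let $h$ be an equation whose coefficients have no common factor. It suffices to check (i) in codimension $1$. There we can choose the flex $o$ off the line $\ell$, and we can also do so whenever $E_s$ is smooth. Choose coordinates in which $\ell=\{y=0\}$ and the curve is
$$y^2-(mx+n)y=p(x),\qquad p=x^3+p_1x+p_0.$$
Then $x$ gives a coordinate on $\Phi$, in which $G$ is a unit times $(mx+n)^2+4p(x)$. The pencil of lines through $(\theta,0)$ has the basis $y,x-\theta$, so $D$ maps to $\cY$ by $\xi=(x-\theta)/y$. For this $\xi$ we have
$$\Nm(\xi)=p(x)/y^3,\qquad \xi^\#=(\theta^2+x\theta+x^2+p_1)/y^2.$$
Hence the pencil of linear forms vanishing on $D$ is
\begin{equation}\label{h}
h=\Nm(\xi)+[\xi]_1-\phi\,[\xi]_2+m[\xi^\#]_1+n[\xi^\#]_2.
\end{equation}
Its coefficients are $h_0=0$, $h_0'=1$, $h_i=(x_i-\phi)/p'(x_i)$ and $h_i'=(mx_i+n)/p'(x_i)$. Since $h_1+h_2+h_3=h_1'+h_2'+h_3'=0$, we get
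$$\Det(h)=(h_1h_2'-h_2h_1')^2+4h_1h_2h_3=\frac{(m\phi+n)^2+4p(\phi)}{\disc(p)}.$$
The member $\phi=\infty$ is $[\xi]_2=0$, which corresponds to $\cN=3o$. So the parameter in \eqref{h} and the coordinate $x$ on $\Phi$ differ by an affine map which preserves the three finite branch points. This map is the identity, since the $j$-invariant is neither $0$ nor $1728$ (it has a pole along $\tau=0$). This proves (i). As $\Delta$ is quartic in $h$ and $\{G=0\}$ is smooth, $h$ is nonzero on every fiber. Thus $\cX$ is flat.

For (iii), write $p=(\theta-x_1)^2(\theta-x_3)$, where possibly $x_3=x_1$. The kernel of a noncyclic quotient of $k[\theta]^2$ is $\theta-x_1$ times a submodule of colength $1$ at $x_3$. So these quotients form a $\PP^1$. Put $\nu=p/(\theta-x_1)\in L$, and note that $\nu^2=0$. For a scalar $a$, the quotient $(1,a+r\nu)$ tends to a noncyclic quotient as $r\to\infty$. Its coordinates $(1:\xi:\xi^\#:\Nm\xi)$ tend to $(0:\nu:-a\nu:0)$. Thus the $\PP^1$ is a line, on which \eqref{h} restricts to
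$$(x_1-\phi)-a(mx_1+n).$$
We have $mx_1+n\ne0$ because the curve is smooth at $(x_1,0)$. For $\phi=\infty$ the restriction is $-1$.
\end{proof}

\begin{lemma}\label{R}
There exist a smooth fibration $x\colon R\to W$ in rational surfaces and a morphism $\lambda\colon R\to\PP^1$, defined over $\C$, such that $N=\lambda^{-1}(1)$ is a smooth connected surface of general type. Moreover, $\Sigma\to W$ is \'etale over every critical value of $N\to W$.
\end{lemma}

\begin{proof}
Choose general forms $l_1,\dots,l_4,m_1,\dots,m_4$ of bidegree $(1,1)$ on $\PP^1\times\PP^2$, and put $\lambda=\prod l_i/\prod m_j$. The base locus consists of the sixteen sections $l_i=m_j=0$. Where two of them meet, the base ideal has the form $(ab,c)$ in local coordinates. After blowing up $(a,c)$, the residual base scheme is the strict transform of $b=c=0$. Thus blowing up the sixteen sections one after another resolves $\lambda$, and preserves smoothness over $\PP^1$. A general member of the pencil is a smooth surface of bidegree $(4,4)$, with ample canonical bundle $\cO(2,1)$. It remains to rescale $\lambda$ and to choose a general identification of $\PP^1$ with $W$.
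\end{proof}

We can now construct the fibration. Let $\Omega$ be the algebraic closure of $k((\epsilon))$. Let $\ell(t,x)$ be the line which cuts out the divisor $w(t)+x$ on $W$. Over $\Omega$, consider the morphism
$$T\times R\times S\to B\times\Phi,\qquad (t,r,s)\mapsto\big(\ell(t,x(r)),\,s,\,u(r)^2\big),\qquad u=\frac{\lambda-1}{\epsilon}.$$
Let $X^0\subset Y^0$ be the pullbacks of $\cX\subset\cY\times\Phi$.

\begin{thm}\label{family}
There is a smooth fibration $X\to T$ over $\Omega$ such that $X_t$ is birational to $X^0_t\times\PP^2$ for general $t$.
\end{thm}

\begin{proof}
We verify the hypotheses of Lemma \ref{resolve} for $X^0$ and $C_1,C_2,C_3$. By Lemma \ref{extend}, there is a bundle $\cV$ on $W\times S$ with $\PP(\cV|_\Sigma)\cong P|_\Sigma$. Pull it back to $Y^0$ by $w\times\mathrm{id}$. Locally choose the coordinate $\theta$ on $\ell(t,x)$ so that it vanishes at $w(t)$. Then $p(0)$ is a local equation of the pullback of $\sum C_i$, and $(L/\theta L)^2$ is identified with the restriction of $\cV$ up to a scalar. Therefore
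$$\cV_0=\ker(\cV\to\cQ/\theta\cQ)$$
is globally defined. It is locally free. On the chart \eqref{chart}, its inclusion in $\cV$ is
$$M=\begin{pmatrix}a_0&-b_0\\-c&-z\end{pmatrix},\qquad\det M=p(0).$$
We restrict $M$ to $X^0$.

The critical values of $u^2$ are $0$, $\infty$, and elements transcendental over $k$. By Lemma \ref{deform}(iii) and (iv), the divisor $G(u^2,s)=0$ in $R\times S$ is smooth. By Lemmas \ref{smooth} and \ref{pencil}(i), the morphism $X^0\to T$ is therefore smooth wherever $Y^0_t$ is smooth.

Let $Z_t$ be the triple cover of $W\times S$ given by the lines $\ell(t,x)$. It is the total transform of $E$ in $(\mathrm{Bl}_{w(t)}\Pi)\times S$. Thus it can be singular only where $\theta=0$, the point $s$ is a multiple root of $F(w(t),\cdot)$, and $p'(0)=0$. Recall that $R\to W$ is smooth, and that
$$p'(0)=a_0-a_1z-cb_1.$$
It follows that $z=c=b_0=a_0=0$ at any singular point of $Y^0_t$, and that the point lies over two of the $C_i$. This proves (i).

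At a special point, $E_s$ is smooth by Lemma \ref{deform}(ii), and $\ell(t,x)$ is tangent to it at $w(t)$. Hence $p'(0)$ has a simple zero as a function of $x$. So we may replace $x$ by $a_0$ as a coordinate on the ambient space of \eqref{chart}. The coordinates are then $t$, $s$, the four entries of $M$, the function $b_1$, and two coordinates along the fibers of $R\to W$. The $b_1$-axis is the line of noncyclic quotients. By Lemma \ref{pencil}(iii), $h$ has a simple zero on it, so the equation $h=0$ eliminates $b_1$. After rescaling a basis vector by a unit, we obtain (ii). This description also shows that $X^0$ is normal.
\end{proof}

It remains to distinguish the fibers. We first describe what happens to $P$ and $P'$ at $\tau=0$. We give $\C((\tau))(s)$ the Gauss valuation, whose residue field is $\C(S)$. We replace $\tau$ by a root of $\tau$ whenever this is convenient.

\begin{lemma}\label{norm}
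After replacing $\tau$ by a root, the following holds for every complete discretely valued extension $K$ of $\C((\tau))(s)$, with residue field $\kappa$.
\begin{enumerate}[\rm(i)]
\item Assume that $\kappa\supset\C(\Gamma)$, so that $F_0=\ell_1\ell_2\ell_3$. Let $z\in E(K)$ reduce to a smooth point $\bar z$ of the triangle on the side $\ell_1$. If $z$ lifts to $P$, then
$$\big((\ell_2/\ell_3)(\bar z),\,\delta_1\big)=0\in\Br\kappa.$$
\item Assume that $\sqrt{\delta_1},\sqrt{\delta_2}\in\kappa$, and let $\phi_\pm$ be the roots of $q$. Let $z\in E'(K)$ reduce to a point with coordinate $\bar\phi\ne\phi_\pm$. If $z$ lifts to $P'$, then
$$\big((\bar\phi-\phi_+)/(\bar\phi-\phi_-),\,\chi\big)=0\in\Br\kappa.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_1\subset K$ be the unramified extension of the completion of $\C((\tau))(s)$ with residue field $\C(\Gamma)$ in case (i), and $\C(S)(\sqrt{\delta_1},\sqrt{\delta_2})$ in case (ii). Let $K_2/K_1$ be the unramified cyclic extension given by $\sqrt{\delta_1}$ and by $\chi$ respectively. We may assume that $K_2\not\subset K$.

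In case (i), $E$ has a $K_1$-point, so $D\cong E'$ over $K_1$. In case (ii), $E'$ has a $K_1$-point, so $D\cong E$. A point of $y^2=\delta_1q^2$ gives a square root of $\delta_1$ or $\delta_2$, and a point of a triangle singles out one of its sides. Since $\delta$ is a square in the residue field of $K_1$, every finite extension of $K$ over which $D$ has a point contains $K_2$. Thus the effective divisor given by a lift of $z$ is the norm of a point of $D(KK_2)$.

The curve $J$ has split multiplicative reduction over $K_1$, so it is a Tate curve with some parameter $q_J$. On each component of the reduction of $E$, respectively $E'$, fix the reduction of a $K_1$-point $z_0$ lying in the smooth locus. The residue field of $K_1$ has trivial Brauer group. Hence, after replacing $\tau$ by a sixth root, these points lift to $P$, respectively $P'$, and $q_J$ is a norm from $K_2$. Take $z_0$ on the same component as $z$. Then $z-z_0\in K^*/q_J^{\Z}$ is a norm, and each of its representatives in $K^*$ is a norm from $KK_2$.

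The smooth locus of this component is $\mathbb G_m$, with the coordinate $\zeta$ appearing in the symbol. Translation by $-z_0$ maps it to the identity component of the N\'eron model. This map is an isomorphism: the models have the same invariants, so their invariant differentials agree up to a unit, and a birational \'etale morphism is an open immersion. Therefore $z-z_0$ is represented by a unit with residue $(\zeta(\bar z)/\zeta(\bar z_0))^{\pm1}$. This residue is a norm, and so is $\zeta(\bar z_0)$ by Tsen's theorem.
\end{proof}

We will apply Lemma \ref{irr} twice, in the following situation. We have an open subset $\mathcal U$ of an affine space over a discrete valuation ring containing $\C[[\tau]]$, with special fiber $U$. Over it there is a finite \'etale cover with integral special fiber, whose generic fiber is pulled back from $Z\to B$ or from $E'\to\Phi\times S$. After replacing $\tau$ by a root, the pullback of $P$ or $P'$ is unramified along the special fiber. So it extends after shrinking $\mathcal U$. Its Weil restriction is smooth and projective over $\mathcal U$, and we denote its special fiber by $Y_0$.

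The corestrictions of $P$ and $P'$ vanish, because $\Br B=\Br(\Phi\times S)=0$. Hence $\Br\kappa(U)\to\Br\kappa(Y_0)$ is injective. A valuation with no center on $Y_0$ has no center on $U$. Finally, Lemma \ref{norm} applies to the tautological points over any extension of $\kappa(Y_0)$ which contains the required fields.

\begin{lemma}\label{three}
Let $H'$ be a $k$-variety fibered over $\PP^1_u\times S$ whose generic fiber is the Weil restriction of $P'$ along the double cover $y^2=G(u^2,s)$. Then $H'$ is not stably rational.
\end{lemma}

\begin{proof}
The special fiber of the cover is given by $\sqrt{\delta_1}$. Let $C\subset\PP^1_u\times S$ be the complex curve $q(u^2,s)=0$, that is,
$$\delta_1(u^2+1)^2=-e^2u^2.$$
Both $\delta_1$ and $\delta_2$ are squares on it, and it has degree $4$ over $S$. So $C$ is integral, with function field $\C(S)(\sqrt{\delta_1},\sqrt{\delta_2})$. The character $\chi$ is nontrivial and unramified on the normalization of $C$. By the exact sequence of \cite[Theorem 1]{AM72}, there is a class $\alpha\in\Br\C(u,s)$ which is ramified only along $C$, with residue $\chi$. We remove $C$ from $U$. Then $\alpha$ gives a nonzero class on $Y_0$, which vanishes at all complex points.

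Consider a valuation of $\C(Y_0)$ whose center on $\PP^1_u\times S$ is a point or a curve. Over the henselization at a closed point, all residues of $\alpha$ vanish, so $\alpha$ vanishes. At the generic point of a curve other than $C$, it vanishes over the completion by Tsen's theorem. The completion at $C$ contains $\sqrt{\delta_1}$ and $\sqrt{\delta_2}$. There $(u^2-\phi_+)/(u^2-\phi_-)$ has valuation $\pm1$, and comparing residues gives
$$\alpha=\pm\big((u^2-\phi_+)/(u^2-\phi_-),\,\chi\big).$$
This class vanishes over the completion of $\C(Y_0)$ by Lemma \ref{norm}(ii). By Lemma \ref{irr}, $H'$ is not stably rational over any of the fields $\C((\tau^{1/n}))$, and hence not over $k$.
\end{proof}

The morphism $N\to W$ defines a point $x\in W(k(N))$. For $t\in T(\C)$, let $H_t$ be the restriction of $\cY$ to $\{\ell(t,x)\}\times S$. It is a variety over $k(N)$, and it is geometrically rational by Tsen's theorem.

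\begin{lemma}\label{two}
Let $K$ be a finite extension of $k(N)$. Then $H_t$ is not stably rational over $K$ for all but finitely many $t\in T(\C)$.
\end{lemma}

\begin{proof}
Extend the Gauss valuation of $k(N)$ to $K$. Its residue field $\kappa_0$ is finite over $\C(N)$. Let $\kappa_1$ be the algebraic closure of $\C(W)=\C(x)$ in $\kappa_0$. These fields do not depend on $t$.

Let $\psi\colon T\to W$ be the composition of $v$ with the projection from $w(t)$. By Lemma \ref{triangle}(iii), for general $t$ it has degree at least $2$, and the line joining $w(t)$ to each $v(t^*)$ is a general line through a smooth point of $v(T)$. Hence the fiber of $\psi$ through $t^*$ is reduced and contains no other zero of $\delta\circ\rho$. Since $v(t^*)\notin W$, the point $\psi(t^*)$ moves with $t$. So we may also assume that $\kappa_1$ is unramified over it.

Let $t_1,t_2$ be distinct preimages under $\psi$ of the generic point $x$, and put $s_i=\rho(t_i)$. The generic line $\ell=\ell(t,x)$ is not a side of any triangle, so $s_1\ne s_2$. The four elements $\delta_j(s_i)$ are independent modulo squares in $\kappa_1(t_1,t_2)$. Indeed, at a place where $t_i$ specializes to a simple zero of $\delta_j\circ\rho$, the element $\delta_j(s_i)$ has odd valuation and the other three have even valuation. Therefore $\gamma=\delta_1(s_1)$ is not a square in
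$$\kappa_2=\kappa_1\Big(t_1,t_2,\sqrt{\delta(s_1)},\sqrt{\delta(s_2)},\sqrt{\delta_1(s_1)\delta_1(s_2)}\Big).$$
It is not a square in the regular extension $\kappa=\kappa_0\otimes_{\kappa_1}\kappa_2$ of $\kappa_2$ either.

Suppose that $H_t$ is stably rational over $K$. Then it is stably rational over a discretely valued subfield, and hence over a discretely valued extension of this subfield with residue field $\kappa$. The special fiber of the triple cover is birational to $\rho\colon T_\kappa\to S_\kappa$. We choose the model of $H_t$ so that $Y_0\to U$ is defined over $\kappa_2$ and $s_1,s_2\notin U$. The quaternion class
$$\alpha=\big((s-s_1)/(s-s_2),\,\gamma\big)$$
is nonzero on $Y_0$, since its residue at $s_1$ is nontrivial.

As $\kappa_2$ is the function field of a complex curve, $Y_0$ has a $\kappa_2$-point, and $\alpha$ vanishes there. For the same reason, $\alpha$ vanishes over the completion at every point of $S_\kappa\setminus U$ other than $s_1,s_2$. Over the completion at $s_i$ it equals $(s-s_i,\gamma)$.

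The fiber of $\rho$ over $s_i$ has a rational point and square discriminant, so this completion contains $\C(\Gamma)$. Number the sides of the triangle so that $\ell_1\cap\ell_2$ specializes to $v(t_i)$, and put $\bar z=\ell\cap\ell_1$. Since $\psi$ is \'etale at $t_i$, the function $(\ell_2/\ell_3)(\bar z)$ has a simple zero at $s_i$, with leading coefficient in $\kappa_2$. Moreover, $\delta_1(s_i)$ equals $\gamma$ modulo squares. By Tsen's theorem again,
$$\alpha=\big((\ell_2/\ell_3)(\bar z),\,\delta_1\big)$$
over this completion. By Lemma \ref{norm}(i), $\alpha$ vanishes over the completion of $\kappa(Y_0)$ at every valuation centered over $s_i$. This contradicts Lemma \ref{irr}.
\end{proof}

\begin{thm}\label{distinct}
Let $t_0\in T(\C)$ be general. Then $X^0_t$ is not stably birational to $X^0_{t_0}$ over $\Omega$ for all but finitely many $t\in T(\C)$.
\end{thm}

\begin{proof}
Let $\mathcal R$ be the blow-up of $R\times\Spec k[[\epsilon]]$ along $N\times\{0\}$. Its special fiber is the union of $R$ and $N\times\PP^1_u$, which meet along $N$. The function $u$ extends to a morphism on $\mathcal R$, equal to $\infty$ on $R$. Pulling back $\cX$ to $\mathcal R\times S$ gives a flat model of $X^0_t$. Let $R_t$, $V_t$ and $U_t$ be its restrictions over $R$, $N\times\PP^1_u$ and $N$.

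We claim that these three varieties are smooth for general $t$. The surface $Z_t$ is smooth for general $t$. Let $x_0$ be a critical value of $N\to W$. By Lemma \ref{R}, $E\to\Pi$ is \'etale over $x_0$. By Bertini's theorem, the preimage in $E$ of a general line through $x_0$ is smooth. So $x_0$ is not a critical value of $Z_t\to W$, and $Z_t\times_WN$ is smooth. Thus the three pullbacks of $\cY$ are smooth. The divisors $G(\infty,s)=0$ and $G(u^2,s)=0$ are smooth by Lemma \ref{deform}, and the claim follows from Lemma \ref{smooth}.

The model is therefore regular, with reduced simple normal crossing special fiber $R_t+V_t$ and double locus $U_t$. If $X^0_t$ and $X^0_{t_0}$ are stably birational, Theorem \ref{NS}(i) gives
$$[R_t]+[V_t]+[U_{t_0}]=[R_{t_0}]+[V_{t_0}]+[U_t].$$
Hence $U_t$ is stably birational to $R_t$, $V_t$ or $U_{t_0}$. By \cite{GHS03}, $R_t$ is rationally connected, while $U_t$ and $V_t$ have maximal rationally connected quotient $N$. This excludes $R_t$. In the other two cases, the stable birational equivalence induces a birational automorphism of $N$.

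The scheme $P'$ splits over the curve $y^2=G(\infty,s)$ by Tsen's theorem. By Lemmas \ref{dp} and \ref{pencil}(ii), the generic fiber of $U_t\to N$ is therefore stably birational to $H_t$. In particular, it is geometrically stably rational. Over the algebraic closure of $k(N)$, the scheme $P$ splits on the preimage of $\ell(t,x)$ in $E$, which is a curve. So the geometric generic fiber of $V_t\to N$ is stably birational to a base change of $H'$. Lemma \ref{three} now excludes $V_t$.

Finally, $N$ has only finitely many birational automorphisms $\sigma$, since it is of general type. Choose a finite extension $K$ of $k(N)$ over which all the varieties $\sigma^*H_{t_0}$ are rational. If $U_t$ is stably birational to $U_{t_0}$, then $H_t$ is stably rational over $K$. By Lemma \ref{two}, this happens for only finitely many $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The field $\Omega$ is algebraically closed of characteristic zero and has the cardinality of the continuum, so it is isomorphic to $\C$. Take the fibration of Theorem \ref{family}. Its general fiber is birational to the product of $\PP^2$ with a del Pezzo surface fibration over the rational fourfold $R\times S$. Thus it has dimension $8$ and is rationally connected by \cite{GHS03}. Since the fibration is smooth, all its fibers are rationally connected. By Theorem \ref{distinct}, they are not all stably birational. By Theorem \ref{NS}(ii), the fibers stably birational to a given one then lie over a countable subset of $T$.
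\end{proof}

\begin{proof}[Proof of Corollary \ref{base}]
Pull back the fibration of Theorem \ref{main} to $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groth}]
By \cite{LL03}, two smooth projective varieties have the same class modulo $[\A^1]$ if and only if they are stably birational. Since $[\PP^1]\equiv1$ modulo $[\A^1]$, both assertions follow from Theorem \ref{main}.
\end{proof}

\end{document}
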